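\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{dfnz}[teo]{Definition}
\newtheorem{prob}[teo]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title[Conservation Laws and Special Bounded Variation]{Scalar Conservation Laws and Special Functions of Bounded Variation in Several Space Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $SBV$ regularity theorem for genuinely nonlinear scalar conservation laws fails in every space dimension $d\geq2$. A lasting Cantor part is generated by $SBV$ data if $d\geq3$, and by Lipschitz data if $d\geq5$.
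\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our subject is the Cantor part of the derivative of the entropy solutions of
\begin{equation}\label{law}
\begin{cases}
\partial_tu+\dive f(u)=0&\text{in }(0,+\infty)\times\R^d,\\
u(0,\cdot)=u_0&\text{in }\R^d,
\end{cases}
\end{equation}
where $f:\R\to\R^d$ is smooth and nonlinear in the following sense.

\begin{dfnz}
The flux $f$ is \emph{nondegenerate} at $v\in\R$ if the vectors $f''(v),\dots,f^{(d+1)}(v)$ are linearly independent.
\end{dfnz}

The model is the Burgers flux $f(v)=(v^2,\dots,v^{d+1})$, which is nondegenerate at every value. See~\cite{LPT} for weaker conditions of genuine nonlinearity.

If $u_0$ is bounded and of class $BV_\loc$, so is $u(t)=u(t,\cdot)$. Its derivative is then the sum of an absolutely continuous part, a jump part and a \emph{Cantor part}. When the last one vanishes, $u(t)$ belongs to the space $SBV_\loc$ (see~\cite{AFP}).

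Ambrosio and De Lellis~\cite{ADL} proved that, if $d=1$ and $f''>0$, then $u(t)\in SBV_\loc$ for all but countably many times, and $u$ is of class $SBV_\loc$ in space--time. Their theorem has been extended to nonconvex fluxes~\cite{Rob} and to genuinely nonlinear systems~\cite{BC} in one space variable, and to uniformly convex Hamilton--Jacobi equations in any dimension~\cite{BDR}.

For Problem~\eqref{law} with $d\geq2$, the evident obstruction is given by the travelling waves of arbitrary shape which exist when a nontrivial linear combination of the components of $f$ is affine. A flux which is everywhere nondegenerate has no such waves. Its entropy solutions gain fractional derivatives~\cite{LPT}, have a rectifiable jump set~\cite{DOW} and are continuous outside it~\cite{Sil}. As far as we know, it has remained undecided whether such a flux removes the Cantor part of the datum, and even whether it preserves the class $SBV$.

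We answer both questions in the negative, for every flux which is nondegenerate at one value at least. If $d\geq2$, there is a continuous $BV_\loc$ datum whose solution has a Cantor part at every time (Theorem~\ref{persist}). So the theorem of Ambrosio and De Lellis holds only for $d=1$. If $d\geq3$, a Cantor part can be present at every positive time although the datum is of class $SBV_\loc$ (Theorem~\ref{three}). If $d\geq4$, this happens with two constant states separated by a $C^1$ hypersurface (Theorem~\ref{four}). If $d\geq5$, there is a Lipschitz datum whose solution has a Cantor part at every time $t\geq1$ (Theorem~\ref{five}). None of these solutions is of class $SBV_\loc$ in space--time.

The Cantor part is emitted by a shock which is the envelope of a family of hypersurfaces ruled by characteristics. We corrugate this family infinitely many times, until the infinitesimal distance between consecutive members vanishes on a set of positive measure. The iteration follows the scheme of Alberti's Lusin type theorem~\cite{Alb} and of Balogh's surfaces with large characteristic set~\cite{Bal}, and the corrugations are those of convex integration~\cite{Gro}. The main difficulty is to preserve a second order inequality, which makes the envelope an admissible shock. Related irregular solutions of one--dimensional laws with a source can be found in~\cite{ABC}, and oscillations along the weakly nonlinear directions of a multidimensional flux in~\cite{Jun}.

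We do not decide whether $SBV$ is preserved when $d=2$, nor what happens for smooth data. These questions are discussed in the last section.

\section{Entropy Solutions and Their Level Sets}

Throughout the paper $d\geq2$. We write $x=(x',z)\in\R^{d-1}\times\R$ and $y=(t,x')$. We set $a(v)=(1,f'(v))\in\R^{d+1}$, and $\bar a(v)\in\R^d$ denotes the vector of its first $d$ components.

A bounded function $u$ is an \emph{entropy solution} in an open set if $\dive_{t,x}\mathcal Q(u)\leq0$ there, whenever $\mathcal Q'=\eta'a$ with $\eta\in C^2$ convex. All our solutions are continuous in time with values in $L^1_\loc$. We use the following standard facts.
\begin{itemize}
\item Problem~\eqref{law} has a unique entropy solution for each bounded datum. It obeys the maximum principle, and it is of class $BV_\loc$ if the datum is. Two entropy solutions in a cone $\{t\geq0,\ |x-x_0|+Lt<R\}$, with values in an interval where $|f'|\leq L$, coincide if they agree at $t=0$ (see~\cite{Kru}).
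\item The Cantor part does not charge sets of finite Hausdorff measure of codimension one. The restriction of an $SBV$ function to almost every line with a given direction is $SBV$ (see~\cite[Proposition~3.92 and Theorem~3.108]{AFP}).
\end{itemize}

We describe solutions by means of the boundaries of their superlevel sets, in the spirit of the kinetic formulation~\cite{LPT} and of Brenier's formulation~\cite{Bre}.

\begin{dfnz}
Let $U\subset\R^d$ be a closed convex set with nonempty interior. A \emph{profile} is a Lipschitz function $H:U\times[\alpha,\beta]\to\R$ which is nondecreasing in the last variable. We associate with it the function
\[
u_H(y,z)=\alpha+\int_\alpha^\beta\one_{\{z>H(y,v)\}}\,dv .
\]
The \emph{drift} of a Lipschitz function $H$, monotone or not, is $R_H(y,v)=a(v)\cdot(-\nabla_yH(y,v),1)$.
\end{dfnz}

The drift vanishes when the graph of each $H(\cdot,v)$ is ruled by lines with direction $a(v)$. Since these graphs are uniformly Lipschitz, $u_H$ is continuous in time with values in $L^1_\loc$, and every $u_H(t)$ has locally bounded variation. Moreover, $u_H(t)$ is continuous if $H(t,\cdot)$ is strictly increasing in $v$, and Lipschitz if $\partial_vH(t,\cdot)$ has a positive lower bound.

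\begin{prop}\label{entropy}
Let $H$ be a profile and $m(y,v)=\int_\alpha^vR_H(y,s)\,ds$. Assume that, for almost every $y$,
\[
m(y,\cdot)\geq0,\qquad m(y,\beta)=0,\qquad m(y,\cdot)\,\partial_vH(y,\cdot)=0\ \text{ almost everywhere}.
\]
Then $u_H$ is an entropy solution in the interior of $U\times\R$.
\end{prop}

\begin{proof}
We have $\mathcal Q(u_H)=\mathcal Q(\alpha)+\int_\alpha^\beta\eta'(v)a(v)\one_{\{z>H\}}\,dv$. Let $\varphi\geq0$ be a test function. We apply the divergence theorem on each epigraph and then integrate by parts in $v$:
\begin{align*}
\int\mathcal Q(u_H)\cdot\nabla\varphi
&=-\iint\eta'(v)\,\varphi(y,H)\,\partial_vm\,dv\,dy\\
&=\iint m\,\bigl[\eta''(v)\varphi(y,H)+\eta'(v)\,\partial_z\varphi(y,H)\,\partial_vH\bigr]\,dv\,dy\geq0 .\qedhere
\end{align*}
\end{proof}

\begin{prop}\label{cantor}
Let $H$ be a profile and fix $t$. Assume that there is a Borel set $A$ of pairs $(x',v)$, of positive measure, such that for every $(x',v)\in A$
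\begin{enumerate}
\item $\partial_vH(t,x',v)=0$,
\item $v$ belongs to no nontrivial interval on which $H(t,x',\cdot)$ is constant.
\end{enumerate}
Then $u_H(t)$ has a nonzero Cantor part. If this holds for an interval of times, $u_H$ has a nonzero Cantor part in space--time.
\end{prop}

\begin{proof}
Take $x'$ such that the section $A_{x'}$ has positive length, and let $h=H(t,x',\cdot)$. The derivative of $z\mapsto u_H(t,x',z)$ is the image $\mu$ of the Lebesgue measure under $h$. The set $h(A_{x'})$ is Lebesgue negligible by~(1) and contains no atom of $\mu$ by~(2), while its $\mu$--measure is positive. So $\mu$ has a Cantor part. This happens for a set of $x'$ of positive measure, and both claims follow by slicing.
\end{proof}

\begin{rem}\label{global}
Local constructions will suffice. All the values will lie in $[-2,2]$, and $L\geq1$ will be a bound for $|f'|$ there. We shall work on a cone
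\begin{equation}\label{cone}
U=\{(t,x'):\ t\geq0,\ |x'|+Lt\leq r\}.
\end{equation}
Suppose that $u_H$ is an entropy solution and that Proposition~\ref{cantor} applies, with $A\subset\{|x'|<r/4\}$, for $t$ in an interval $J\subset[0,r/(4L)]$. Take any datum with values in $[-2,2]$ which agrees with $u_H(0)$ on the cylinder
\[
\{|x'|\leq r/2,\ |z|\leq\max|H|+r\},
\]
for instance the product of $u_H(0)$ with a smooth cut--off function. By finite speed of propagation, its solution has a Cantor part for every $t\in J$.

Suppose next that $u_0$ is constant outside a ball, and that its solution has a Cantor part for all $t$ in a nontrivial bounded interval $J$. Place the copies $u_0((x-x_j)/\lambda^j)$, $j\geq0$, on the same constant background, with the centres $x_j$ sufficiently far apart. The resulting solution has a Cantor part for every $t\in\bigcup_j\lambda^jJ$. If $\lambda>1$ is close to $1$, this set is a half--line containing $J$.
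\end{rem}

\section{A Transport Equation with a Large Critical Set}

Let $k\in\{1,2\}$ and let $Q=[-\delta,\delta]^{k+1}$, with coordinates $(\xi,w)=(\xi_1,\dots,\xi_k,w)$. We write $\partial_i$ for $\partial/\partial\xi_i$, and we consider the open cone
\[
\Gamma=\{q\in\R^k:\ |q|<2q_k\}.
\]
If $\psi\in C^\infty(Q)$ and $\partial_k\psi>0$, there is exactly one smooth function $\tau$ such that
\begin{equation}\label{transport}
Y\psi=\xi_1,\qquad\text{where}\quad Y=\partial_w-\sum_{i<k}\xi_{i+1}\partial_i-\tau\,\partial_k .
\end{equation}

\begin{dfnz}
A function $\psi\in C^\infty(Q)$ is \emph{admissible} if $\nabla_\xi\psi\in\Gamma$ and $Y\tau>1$ at every point of $Q$.
\end{dfnz}

Given $\rho>0$, let $\psi_0$ solve the linear equation~\eqref{transport} with coefficient $\tau_0=2w$ and with $\psi_0(\xi,0)=\rho\,\xi_k/2$. For all sufficiently small $\delta$, this function is admissible and $|\nabla_\xi\psi_0|<\rho$ on $Q$. We want to deform it so that $\nabla_\xi\psi$ vanishes on a set of positive measure.

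\begin{lemma}\label{step}
Let $\psi$ be admissible, let $\Omega\subset Q$ be a nonempty open subset of $\R^{k+1}$ on which $|\nabla_\xi\psi|<M$, and let $0<\vartheta<1$. For every $\e>0$ there are an admissible function $\widetilde\psi$, with coefficient $\widetilde\tau$, and an open set $\widetilde\Omega\subset\Omega$ such that
\begin{enumerate}
\item $|\widetilde\psi-\psi|+|\widetilde\tau-\tau|<\e$ on $Q$,
\item $|\nabla_\xi\widetilde\psi-\nabla_\xi\psi|\leq4M/\vartheta$ and $\partial_k\widetilde\psi\geq\partial_k\psi/4$ on $Q$,
\item $|\nabla_\xi\widetilde\psi|<M/2$ on $\widetilde\Omega$, and $|\widetilde\Omega|\geq(1-\vartheta)|\Omega|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth $1$--periodic function $h$ with $-2/3\leq h'\leq3/\vartheta$, such that $h'=-2/3$ on an open interval $I$ of length $1-\vartheta/3$.

The field $Y$ is transversal to the hyperplanes $\{w=w_0\}$. Hence, near any point $(\xi^0,w_0)\in\Omega$, there is a smooth function $\theta$ with $Y\theta=0$ and $\theta=\psi$ on $\{w=w_0\}$. At that point $\nabla_\xi\theta=\nabla_\xi\psi$. Fix $\e'>0$. Vitali's covering theorem gives finitely many disjoint closed balls $B_i\subset\Omega$, smooth functions $\theta_i$ and cut--off functions $\chi_i$ with the following properties:
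\[
Y\theta_i=0,\qquad|\nabla_\xi\theta_i-\nabla_\xi\psi|<\e'\qquad\text{on }B_i,
\]
$\chi_i$ has values in $[0,1]$ and support in the interior of $B_i$, and $\chi_i=1$ on open balls $B_i'$ of total measure at least $(1-\vartheta/3)|\Omega|$. For $\ell>0$ we define
\[
\widetilde\psi=\psi+\ell\sum_i\chi_i\,h(\theta_i/\ell),\qquad
\widetilde\Omega=\bigcup_i\bigl(B_i'\cap\{\theta_i/\ell\in I+\mathbb Z\}\bigr).
\]
We work in one ball and omit the index. There
\[
\bigl|\nabla_\xi\widetilde\psi-\bigl(1+\chi h'(\theta/\ell)\bigr)\nabla_\xi\psi\bigr|\leq3\e'/\vartheta+O(\ell).
\]
The factor $1+\chi h'$ lies in $[1/3,1+3/\vartheta]$ and equals $1/3$ on $\widetilde\Omega$. Moreover, $\nabla_\xi\psi(Q)$ is a compact subset of $\Gamma$. Taking first $\e'$ and then $\ell$ small, we obtain $\nabla_\xi\widetilde\psi\in\Gamma$, property~(2) and the first half of~(3). For small $\e'$ we also have $\nabla\theta_i\neq0$, so $|\widetilde\Omega|$ tends to $(1-\vartheta/3)\sum_i|B_i'|$ as $\ell\to0$. This completes~(3).

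It remains to control $\widetilde\tau$. The field associated with $\widetilde\psi$ is $\widetilde Y=Y-(\widetilde\tau-\tau)\partial_k$. Since $Y\theta=0$, equation~\eqref{transport} gives
\[
\widetilde\tau-\tau=\frac{Y(\widetilde\psi-\psi)}{\partial_k\widetilde\psi}=\ell\,F(\xi,w,\theta/\ell,\ell),
\]
where
\[
F(\xi,w,s,\ell)=\frac{h(s)\,Y\chi}{\partial_k\psi+h'(s)\,\chi\,\partial_k\theta+\ell\,h(s)\,\partial_k\chi}.
\]
For small $\ell$ the denominator is bounded away from zero, so $F$ is bounded together with its first derivatives. Therefore $\widetilde\tau-\tau=O(\ell)$, which proves~(1), and $\partial_k\widetilde\tau=O(1)$. Using $Y\theta=0$ once more, we get $Y(\widetilde\tau-\tau)=O(\ell)$. Thus
\[
\widetilde Y\widetilde\tau=Y\tau+Y(\widetilde\tau-\tau)-(\widetilde\tau-\tau)\,\partial_k\widetilde\tau=Y\tau+O(\ell),
\]
and $\widetilde\psi$ is admissible for small $\ell$.
\end{proof}

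We start from $\psi_0$ and from an open ball $\Omega_0\subset Q$. We define $\psi_{j+1}$, $\tau_{j+1}$ and $\Omega_{j+1}$ by applying the lemma to $\psi_j$ and $\Omega_j$, with
\[
M=2^{-j}\rho,\qquad\vartheta=(j+2)^{-2},\qquad\e=\e_j .
\]
We always require $\e_{j+1}\leq\e_j/2$. Since $\e_j$ is chosen after $\psi_j$, \emph{we are free to impose on it further upper bounds which depend on $\psi_0,\dots,\psi_j$}.

\begin{prop}\label{limit}
We have $\sum_j\|\psi_{j+1}-\psi_j\|_{C^1}<\infty$. The limits $\psi=\lim\psi_j\in C^1(Q)$ and $\tau=\lim\tau_j\in C^0(Q)$ satisfy~\eqref{transport} and
\[
|\psi-\psi_j|+|\tau-\tau_j|\leq2\e_j,\qquad\nabla_\xi\psi\in\overline\Gamma,\qquad|\nabla_\xi\psi|\leq100\rho .
\]
Moreover, $\nabla_\xi\psi=0$ on a Borel set $Z\subset\Omega_0$ of positive measure.
\end{prop}

\begin{proof}
The increments of $\psi_j$ and $\tau_j$ are summable by property~(1) of the lemma. By~(2), those of $\nabla_\xi\psi_j$ have sum at most $4\rho\sum_j2^{-j}(j+2)^2=88\rho$. Those of $\partial_w\psi_j$ are then summable by~\eqref{transport}. Finally, $\nabla_\xi\psi=0$ on $Z=\bigcap_j\Omega_j$, and $|Z|\geq|\Omega_0|\prod_j(1-(j+2)^{-2})=|\Omega_0|/2$.
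\end{proof}

\section{Families of Ruled Hypersurfaces}

From now on $f$ is nondegenerate at a value $v_*$. We treat four cases together, each governed by an integer $k$ and by a polynomial $\Pi_w$ of degree at most $d+1$:
\[
\begin{array}{llll}
\text{Case I}&d\geq2,&k=1,&\Pi_w(v)=(v-w)^3,\\
\text{Case II}&d\geq3,&k=1,&\Pi_w(v)=(v-w)^3(1-v),\\
\text{Case III}&d\geq4,&k=2,&\Pi_w(v)=(v-w)^4(1-v),\\
\text{Case IV}&d\geq5,&k=2,&\Pi_w(v)=(v-w)^4(1-v)(9/8-v).
\end{array}
\]

\begin{lemma}\label{normal}
After an affine change of the unknown and a rotation of $\R^d$, there are $\delta_0\in(0,1/2]$, a smooth curve $\nu(w)=(n(w),1)\in\R^d\times\R$ and a smooth family of functions $P_w$, for $|w|\leq\delta_0$, such that
\[
P_w'(v)=\nu(w)\cdot a(v)
\]
and $P_w(v)/\Pi_w(v)$ extends to a smooth positive function on $[-1,1]\times[-\delta_0,\delta_0]$. In Case~IV, moreover, $P_0''(1)>0$, and $P_0'$ has only one zero in $(0,1]$, which is simple and less than $1$.
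\end{lemma}

\begin{proof}
Replace $u$ by $(u-v_*)/\kappa$, hence $f(v)$ by $f(v_*+\kappa v)/\kappa$. By nondegeneracy, every polynomial $\Pi$ of degree at most $d+1$ is the Taylor polynomial of order $d+1$ at $0$ of a unique function $\mathcal T\Pi$ in the span of $1,v,f_1,\dots,f_d$. By Taylor's formula, $\mathcal T\Pi\to\Pi$ in $C^\infty([-2,2])$ as $\kappa\to0$.

For $|w|\leq1/2$ we set $P_w=\mathcal T(\Pi_w+\Lambda_w)$. In Case~I, $\Lambda_w$ is the polynomial of degree at most $2$ for which $P_w$ vanishes to order $3$ at $w$. In the other cases it is the polynomial of degree at most $k+2$ for which $P_w$ vanishes at $1$ and to order $k+2$ at $w$. These linear systems are small perturbations of Hermite interpolation. So, for small $\kappa$, they are uniquely solvable and $\Lambda_w\to0$ smoothly. It follows that $P_w/\Pi_w\to1$ smoothly on $[-1,1]\times[-1/2,1/2]$.

In Case~IV, $\Pi_0''(1)=1$, and $\Pi_0'(v)/v^3$ is a quadratic polynomial with one root in $(0,1)$ and one in $(1,9/8)$. This gives the last assertion for small $\kappa$.

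Finally, $P_w'=\nu(w)\cdot a$ for a smooth curve $\nu$. The spatial part of $\nu(0)$ is not zero, because $P_0$ is not affine. After a rotation, the last component of $\nu(w)$ is positive for small $w$, and we divide $\nu(w)$ and $P_w$ by it.
\end{proof}

For $i\geq0$ and $q\in\R^k$ we put
\[
p_i(y,w)=(-1)^in^{(i)}(w)\cdot y,\qquad p=(p_1,\dots,p_k),\qquad
P_{w,q}=P_w+\sum_{i=1}^kq_i(-\partial_w)^iP_w .
\]
For $0\leq i\leq k+1$, the function $(-\partial_w)^iP_w$ has at $v=w$ a zero of order exactly $k+2-i$, with positive leading coefficient. Consequently,
\begin{equation}\label{rates}
\bar a(w)\cdot\nabla_yp_i=0\quad(1\leq i\leq k),\qquad
\bar a(w)\cdot\nabla_yp_{k+1}=:\gamma(w)>0,
\end{equation}
and $P_{w,q}(w)=P'_{w,q}(w)=0$.

\begin{lemma}\label{signs}
The following statements hold for $|w|\leq\delta_0$.
\begin{enumerate}
\item For fixed $t$ and $w$, the affine map $x'\mapsto p_1$ is onto in Case~I, and $x'\mapsto(p_1,\dots,p_{k+1})$ is onto in the other cases.
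\item In Cases II--IV, $P_{w,q}(1)=0$. There is $\rho_0>0$ such that $P_{w,q}\geq0$ on $[w,1]$ whenever $q\in\overline\Gamma$ and $|q|\leq100\rho_0$.
\item In Cases III and IV, there is $s_0\in(0,\delta_0]$ such that $P''_{w,q}(v)\geq0$ whenever $q\in\overline\Gamma$ and $|v|,|w|\leq s_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If a combination of the $p_i$, with $i\geq1$, does not depend on $x'$, the same combination of the functions $(-\partial_w)^iP_w$ is affine in $v$. In Case~I, $\partial_wP_w$ has a zero of order exactly two, so it is not affine. In the other cases the combination vanishes at $w$ and at $1$, hence identically. Its coefficients are then zero, because its terms vanish to distinct orders at $w$. This proves~(1).

Write $P_w=s^{k+2}(1-v)g(v,w)$, with $s=v-w$ and $g>0$. Then
\[
P_{w,q}(v)=(1-v)\Bigl[g\,\Bigl(s^{k+2}+\frac{(k+2)!}{2}\,q_ks^2\Bigr)+O(|q||s|^3)\Bigr].
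\]
Let $s\geq0$ and let $q\in\overline\Gamma$ be small. If $k=1$, the error is absorbed by $gs^3$. If $k=2$, it is absorbed because $2|q|s^3\leq|q|^{1/2}(s^4+|q|s^2)$ and $|q|\leq2q_2$. This proves~(2). For $k=2$ we also have
\[
P''_{w,q}(v)=(1-w)\,g(w,w)\,(12s^2+24q_2)+O(|s|^3+|q||s|),
\]
which gives~(3).
\end{proof}

We now fix $\rho>0$, with $\rho\leq\rho_0$ in Cases II--IV. Next we fix $\delta\leq\delta_0$, small enough for the construction of Section~3. Finally, we fix $r>0$ such that
\[
|p_i(y,w)|\leq\delta/4\qquad\text{for }|y|\leq r,\ |w|\leq\delta,\ 1\leq i\leq k+2 .
\]
The cone $U$ is defined by~\eqref{cone} with this $r$. We carry out the iteration with $\e_0\leq\delta/8$; the ball $\Omega_0$ will be specified in each application. For $|y|\leq r$ and $|w|\leq\delta$ we define
\[
\phi(y,w)=-p_0-\psi(p,w),\qquad D(y,w)=p_{k+1}-\tau(p,w).
\]
The functions $\phi_j$ and $D_j$ are obtained in the same way from $\psi_j$ and $\tau_j$.

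\begin{prop}\label{sheets}
If the numbers $\e_j$ decrease fast enough, the following statements hold.
\begin{enumerate}
\item $R_\phi=0$, $\ \partial_w\phi=D\,\partial_k\psi(p,w)$ and $D(y+s\bar a(w),w)=D(y,w)+s\gamma(w)$. The same is true of $\phi_j$, $D_j$ and $\psi_j$.
\item $|D+2w|\leq\delta/2$. There is a continuous function $W(y)$, with values in $(-\delta,\delta)$, such that $D(y,w)$ has the sign of $W(y)-w$.
\item $\phi(y,\cdot)$ is strictly increasing on $[-\delta,W(y)]$ and strictly decreasing on $[W(y),\delta]$.
\item The envelope $\sigma(y)=\phi(y,W(y))$ is of class $C^1$, and
\[
a(v)\cdot(-\nabla\sigma(y),1)=P'_{W(y),q}(v)\qquad\text{for every }v,
\]
where $q=q(y)\in\overline\Gamma$ and $|q|\leq100\rho$.
\end{enumerate}
\end{prop}

\begin{proof}
With $q=\nabla_\xi\psi(p,w)$, the definitions give
\begin{equation}\label{conormal}
a(v)\cdot(-\nabla_y\phi(y,w),1)=P'_{w,q}(v),
\end{equation}
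which vanishes at $v=w$. Since $\partial_wp_i=-p_{i+1}$, equation~\eqref{transport} yields
\[
\partial_w\phi=p_1-\partial_w\psi+\sum_{i=1}^kp_{i+1}\,\partial_i\psi=(p_{k+1}-\tau)\,\partial_k\psi .
\]
The last identity in~(1) follows from~\eqref{rates}.

The bound in~(2) holds for $D$ and for every $D_j$, by the choice of $r$ and $\e_0$. So $D_j(y,-\delta)>0>D_j(y,\delta)$. Let $Y_j$ be the field associated with $\psi_j$. At a zero of $D_j$ we have $p_{k+1}=\tau_j$, hence
\[
\partial_wD_j=-p_{k+2}-Y_j\tau_j<0
\]
by admissibility. Thus $D_j(y,\cdot)$ has a single zero $W_j(y)$, which is continuous in $y$ and is the only critical point of $\phi_j(y,\cdot)$.

By compactness, there is $\mu_j>0$ such that $|D_j|\geq\mu_j$ where $|w-W_j(y)|\geq2^{-j}\delta$, and such that $\phi_j(y,\cdot)$ oscillates by at least $\mu_j$ on every interval of length $2^{-j}\delta$. We require $4\e_j<\mu_j$. Then $D$ has the sign of $W_j(y)-w$ where $|w-W_j(y)|\geq2^{-j}\delta$. As $j$ is arbitrary, $D(y,\cdot)$ has a single zero $W(y)$, and $W_j\to W$ uniformly. This proves~(2). The same requirement shows that $\phi(y,\cdot)$ is constant on no interval. Together with~(1) and~(2), this gives~(3).

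By~(3), $\sigma$ is the maximum in $w$ of the $C^1$ function $\phi$, and the maximum point is unique. Hence $\sigma\in C^1$ and $\nabla\sigma(y)=\nabla_y\phi(y,W(y))$, so~(4) follows from~\eqref{conormal}.
\end{proof}

The first conclusion needs no shock.

\begin{teo}\label{persist}
Let $d\geq2$ and let $f$ be nondegenerate at some value. There is a bounded continuous datum $u_0\in BV_\loc(\R^d)$ such that $u(t)\notin SBV_\loc(\R^d)$ for every $t\geq0$.
\end{teo}

\begin{proof}
We use Case~I, and we take for $\Omega_0$ a ball of radius $\delta_1<\delta/4$ centred at $(0,-3\delta/4)$. On $U\times[-\delta,-\delta/2]$ we have $D>0$, so $H=\phi$ is a strictly increasing profile with zero drift. By Proposition~\ref{entropy}, $u_H$ is a continuous entropy solution.

By Lemma~\ref{signs}(1), for fixed $t$ the map $(x',w)\mapsto(p_1,w)$ is a submersion. If $\delta_1$ and $t_0$ are small and $0\leq t\leq t_0$, the image of $\{|x'|<r/4\}$ contains $\Omega_0$. The preimage of $Z$ in this set then has positive measure, and $\partial_w\phi=0$ on it. We conclude by Proposition~\ref{cantor} and Remark~\ref{global}.
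\end{proof}

\section{Emission of a Cantor Part by a Shock}

We turn to Cases II--IV. The graph of $\sigma$ will be a shock with the constant state $1$ above it. We set
\[
E(y,w)=D(y,w)-t\gamma(w)=D(y-t\bar a(w),w)
\]
and
\[
\mathcal F=\{(y,w)\in U\times[-\delta,\delta]:\ E(y,w)\leq0\}.
\]
The characteristic of level $w$ through $(y,\phi(y,w))$ touches the shock when $D=0$. So the region $\{E<0<D\}$ consists of characteristics which have left the shock at a positive time. We keep $\phi$ unchanged on $\mathcal F$, and we modify it elsewhere in order to improve the initial datum.

We take for $\Omega_0$ the ball of radius $\delta_1<\delta$ centred at the origin, and we require $\e_0\leq\delta_1$. Then $|\tau|\leq4\delta_1$ on $\Omega_0$. By Lemma~\ref{signs}(1), we can fix in advance $\delta_1$ and $t_0\leq r/(4L)$ so small that the system
\begin{equation}\label{reach}
p(t,x',w)=\xi,\qquad p_{k+1}(t,x',w)=\tau(\xi,w)+t\gamma(w)/2
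\end{equation}
has a solution with $|x'|<r/4$, for all $(\xi,w)\in\Omega_0$ and $0\leq t\leq t_0$.

\begin{prop}\label{shock}
Let $-1\leq\alpha\leq-\delta$, and let $\Phi:U\times[\alpha,\delta]\to\R$ be a Lipschitz function with zero drift. Assume that $\Phi=\phi$ on $\mathcal F$ and that $\partial_w\Phi\geq0$ almost everywhere outside $\mathcal F$. Then
\[
H(y,v)=\Phi(y,\min\{v,W(y)\}),\qquad\alpha\leq v\leq1,
\]
is a profile and $u_H$ is an entropy solution. For every $t\in(0,t_0]$, the hypotheses of Proposition~\ref{cantor} hold with $A\subset\{|x'|<r/4\}$.
\end{prop}

\begin{proof}
If $w\geq W(y)$, then $E\leq D\leq0$ and $\Phi=\phi$. By the assumptions and by Proposition~\ref{sheets}, $\Phi(y,\cdot)$ is therefore nondecreasing before $W(y)$ and decreasing after it. So $H(y,v)$ is the maximum of $\Phi(y,w)$ over $w\leq\min\{v,\delta\}$, which shows that $H$ is a profile.

Where $v<W(y)$ we have $H=\Phi$, so the function $m$ of Proposition~\ref{entropy} vanishes. Where $v>W(y)$ we have $H=\sigma(y)$ and $\partial_vH=0$. There Proposition~\ref{sheets}(4) gives
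\[
m(y,v)=\int_{W(y)}^vP'_{W(y),q}(s)\,ds=P_{W(y),q}(v).
\]
By Lemma~\ref{signs}(2), this is nonnegative and vanishes at $v=1$. Hence $u_H$ is an entropy solution.

Fix $t\in(0,t_0]$ and consider the open set
\[
O=\{(x',w):\ |x'|<r/4,\ |w|<\delta,\ 0<D(t,x',w)<t\gamma(w)\}.
\]
On $O$ we have $H=\phi$, which is locally strictly increasing in $w$. The map $(x',w)\mapsto(p,w)$ is a submersion, and by~\eqref{reach} the image of $O$ contains $\Omega_0$. So the preimage $A\subset O$ of $Z$ has positive measure. On $A$ we have $\partial_wH=D\,\partial_k\psi=0$.
\end{proof}

In Case~II we modify $\phi$ by switching off the corrugations, one at a time.

\begin{teo}\label{three}
Let $d\geq3$ and let $f$ be nondegenerate at some value. There is a bounded datum $u_0\in SBV_\loc(\R^d)$ such that $u(t)\notin SBV_\loc(\R^d)$ for every $t>0$.
\end{teo}

\begin{proof}
We use Case~II, with $\alpha=-\delta$. Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,+\infty)$. On $U\times[-\delta,\delta]$ we define
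\[
E_j=D_j-t\gamma,\qquad\chi_j=\chi(4^jE_j),\qquad
\Phi=\phi_0+\sum_{j\geq0}\chi_j\,(\phi_{j+1}-\phi_j).
\]
The numbers $K_j=\max|\nabla\chi_j|$ and $c_j=\min\partial_1\psi_j>0$ are known before $\e_j$ is chosen. We require
\[
\e_j\leq4^{-j}/2,\qquad K_j\e_j\leq\min\{2^{-j},\,4^{-j}c_j/16\}.
\]
By Proposition~\ref{limit}, the series then converges in $C^1$. Its terms are constant in the direction $\bar a(w)$, so $R_\Phi=0$. On $\mathcal F$ we have $E_j\leq2\e_j\leq4^{-j}$ for all $j$, hence $\Phi=\phi$.

If $\chi_{j+1}>0$ at a point, then $E_{j+1}<4^{-j}/2$, so $E_j<4^{-j}$ and $\chi_j=1$. Consider now a point where $E>0$. There $\chi_j=0$ for large $j$, and we let $j$ be the first index with $\chi_j<1$. The earlier cut--offs equal $1$ and the later ones equal $0$, so their gradients vanish at the point. Therefore
\[
\partial_w\Phi=(1-\chi_j)\,D_j\,\partial_1\psi_j+\chi_j\,D_{j+1}\,\partial_1\psi_{j+1}+(\phi_{j+1}-\phi_j)\,\partial_w\chi_j .
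\]
Here $D_j\geq E_j>4^{-j}$ and $D_{j+1}\geq4^{-j}/2$, while $\partial_1\psi_{j+1}\geq c_j/4$ by Lemma~\ref{step}(2). It follows that
\[
\partial_w\Phi\geq4^{-j}c_j/8-K_j\e_j>0,
\]
and Proposition~\ref{shock} applies.

At $t=0$ we have $E=D$, so $\partial_w\Phi>0$ wherever $w<W$. By the implicit function theorem, $u_H(0)$ is locally Lipschitz below the graph of $\sigma(0,\cdot)$. Above this $C^1$ graph it is constant. Since $u_H(0)$ has bounded variation and the Cantor part does not charge the graph, it is of class $SBV$. We conclude by Remark~\ref{global}.
\end{proof}

When $k=2$, the convexity in Lemma~\ref{signs}(3) allows us to use a centred rarefaction outside $\mathcal F$.

\begin{teo}\label{four}
Let $d\geq4$ and let $f$ be nondegenerate at some value. There is a datum $u_0$ taking only two values, separated by a $C^1$ hypersurface, such that $u(t)\notin SBV_\loc(\R^d)$ for every $t>0$.
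\end{teo}

\begin{proof}
We use Case~III; the argument is identical in Case~IV. Fix $\alpha\in[-s_0,0)$ and take $\delta\leq|\alpha|$. On $U\times[\alpha,\delta]$ consider the $C^1$ function
\[
C(y,w)=\sigma(y-t\bar a(w))+tf_d'(w),
\]
whose drift is zero. By Proposition~\ref{sheets}(4) and Lemma~\ref{signs}(3),
\[
\partial_wC=t\,a'(w)\cdot(-\nabla\sigma,1)=t\,P''_{W,q}(w)\geq0,
\]
where $\nabla\sigma$, $W$ and $q$ are evaluated at $y-t\bar a(w)$.

Let $\Phi=\phi$ on $\mathcal F$ and $\Phi=C$ elsewhere. Since $E(y,-\delta)>0$, the relative boundary of $\mathcal F$ lies in $\{E=0\}$. On that set $w=W(y-t\bar a(w))$, and $R_\phi=0$ gives
\[
\phi(y,w)=\phi(y-t\bar a(w),w)+tf_d'(w)=C(y,w).
\]
So $\Phi$ is Lipschitz, and it satisfies the hypotheses of Proposition~\ref{shock}.

At $t=0$ we have $H(0,x',v)=\sigma(0,x')$ for all $v$. Thus $u_H(0)$ equals $\alpha$ below the graph of $\sigma(0,\cdot)$ and $1$ above it. We choose a bounded $C^1$ domain which agrees with the epigraph in the cylinder of Remark~\ref{global}, and we apply that remark to the datum equal to $1$ in the domain and to $\alpha$ outside it.
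\end{proof}

\section{Lipschitz Initial Data}

The jump in Theorem~\ref{four} can itself be produced from a Lipschitz datum, by the collision of a shock with a compression wave of the opposite orientation. We are now in Case~IV, and $N_0\in\R^d$ denotes the spatial part of $\nu(0)$.

\begin{prop}\label{past}
There are $\alpha\in[-s_0,0)$, a time $T>0$ and a neighbourhood $\mathcal N$ of $N_0$ with the following property. Let $h\in C^1(\R^{d-1})$ satisfy $(-\nabla h,1)\in\mathcal N$ everywhere. Then there is an entropy solution $u$ on $[-T,0]\times\R^d$, with values in $[-2,2]$, such that $u(-T)$ is Lipschitz and
\[
u(0)=\alpha+(1-\alpha)\one_{\{z>h(x')\}} .
\]
\end{prop}

\begin{proof}
We first select the states. By Lemma~\ref{normal}, for $\beta\in(1,2)$ close to $1$ we have $P_0''>0$ and $P_0'<0$ on $[1,\beta]$, and $P_0(\beta)<0$. Choose $\alpha\in[-s_0,0)$ such that $|P_0'|<|P_0(\beta)|/3$ on $[\alpha,0]$. Let $G$ be $P_0$ minus its chord on $[\alpha,\beta]$. Then $G'=P_0'+\mu$, where $\mu\geq|P_0(\beta)|/3$ and $\mu\to0$ as $\beta\to1$. So, for $\beta$ close to $1$, the function $G'$ has only one zero in $[\alpha,\beta]$, and this zero is an interior nondegenerate maximum point of $G$.

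Take $G_0\in(0,\max G)$ such that $G''<0$ on $\{G\geq G_0\}$. For $0\leq s\leq1$ put
\[
I_s=[v_-(s),v_+(s)]=\{v\in[\alpha,\beta]:\ G(v)\geq(1-s)G_0\},\qquad
V(s)=\frac{f(v_+)-f(v_-)}{v_+-v_-}.
\]
The functions $v_\pm$ are smooth, $v_-'<0<v_+'$, and $I_1=[\alpha,\beta]$. Since $N_0\cdot f-G$ is affine and $G(v_-)=G(v_+)$, we have $N_0\cdot(f'(v)-V(s))=G'(v)$. By compactness, there are $c>0$ and a compact neighbourhood $\mathcal N$ of $N_0$ such that, for all $N\in\mathcal N$ and all $s$,
\begin{gather}
N\cdot(f'(v_-)-V)\geq c,\qquad N\cdot(f'(v_+)-V)\leq-c,\label{lax}\\
N\cdot\bigl(f(v)-f(v_-)-(v-v_-)V\bigr)\geq0\quad\text{for }v\in I_s,\label{oleinik}\\
N\cdot f''\leq-c\ \text{ on }I_0,\qquad N\cdot f''\geq c\ \text{ on }[1,\beta].\label{compress}
\end{gather}

All the level sets will be translates of the graph of $h$. Given a Lipschitz map $X(t,v)=(X',X_d)\in\R^{d-1}\times\R$, let $H_X(t,x',v)=h(x'-X')+X_d$. With $N=(-\nabla h(x'-X'),1)\in\mathcal N$, we have
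\begin{equation}\label{translate}
\partial_vH_X=N\cdot\partial_vX,\qquad R_{H_X}=N\cdot(f'(v)-\partial_tX).
\end{equation}

We build a shock which spans the levels $I_s$ at the time $\theta(s)=e^{Ks}-e^K$, where $K$ is a large constant. Let $T=e^K$. Define $S:[\theta(0),0]\to\R^d$ by $S(0)=0$ and $S'(\theta(s))=V(s)$. For $v\in[\alpha,\beta]$, let $s(v)$ be the least $s$ with $v\in I_s$, and let $\theta_v=\theta(s(v))$. We set
\[
X(t,v)=\begin{cases}
S(\theta_v)+(t-\theta_v)f'(v)&\text{if }-T\leq t\leq\theta_v,\\
S(t)&\text{if }\theta_v\leq t\leq0 .
\end{cases}
\]
For $t<\theta_v$ the drift is zero, and
\[
\partial_vX=\theta'(s(v))\,s'(v)\,\bigl(V(s(v))-f'(v)\bigr)+(t-\theta_v)f''(v).
\]
In the interior of $I_0$ we have $s'=0$, so $N\cdot\partial_vX\geq c\,(\theta(0)-t)$ by~\eqref{compress}. Outside $I_0$ we have $|s'|\geq c_1>0$ and $|t-\theta_v|\leq e^{Ks(v)}$. Hence~\eqref{lax} gives
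\[
N\cdot\partial_vX\geq e^{Ks(v)}\Bigl(Kcc_1-\max_{\mathcal N\times[\alpha,\beta]}|N\cdot f''|\Bigr)\geq c,
\]
if $K$ is large. At the time $t=\theta(s)$, the function $H_X$ and the vector $N$ do not depend on $v\in I_s$. Thus $H_X$ is a profile. By~\eqref{translate}, its function $m$ equals the left hand side of~\eqref{oleinik} on $I_s$ and vanishes elsewhere. By Proposition~\ref{entropy}, $u^-=u_{H_X}$ is an entropy solution. It is Lipschitz at $t=-T$, because $\theta(0)+T=1$ and so $\partial_vH_X\geq c$ at that time.

For the compression wave, let $\widehat X(t,v)=tf'(v)$ for $1\leq v\leq\beta$, and
\[
u^+=1+\int_1^\beta\one_{\{z<H_{\widehat X}\}}\,dv .
\]
The drift of $H_{\widehat X}$ is zero, and $\partial_vH_{\widehat X}\leq ct\leq0$ by~\eqref{compress}. After the reflection $z\mapsto-z$, Proposition~\ref{entropy} shows that $u^+$ is an entropy solution. It is Lipschitz at $t=-T$.

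We have $X(t,\beta)=tf'(\beta)=\widehat X(t,\beta)$. So $u^-=\beta$ above the corresponding graph, and $u^+=\beta$ below it. The function $u=u^-+u^+-\beta$ therefore satisfies
\[
\mathcal Q(u)=\mathcal Q(u^-)+\mathcal Q(u^+)-\mathcal Q(\beta)
\]
almost everywhere, for every $\mathcal Q$, and it is an entropy solution. Finally, $X$ and $\widehat X$ vanish at $t=0$, which gives the required $u(0)$.
\end{proof}

\begin{teo}\label{five}
Let $d\geq5$ and let $f$ be nondegenerate at some value. There is a bounded Lipschitz datum $u_0$ such that $u(t)\notin SBV_\loc(\R^d)$ for every $t\geq1$.
\end{teo}

\begin{proof}
Fix $\alpha$, $T$ and $\mathcal N$ as in Proposition~\ref{past}. Then carry out the construction of Theorem~\ref{four} in Case~IV, with this $\alpha$. By Proposition~\ref{sheets}(4), the vector $(-\nabla_{x'}\sigma,1)$ differs from $N_0$ by $O(\rho+\delta)$.

Let $\ell$ be the affine function with $(-\nabla\ell,1)=N_0$ and $\ell(0)=\sigma(0)$. Let $\chi$ be a smooth function with values in $[0,1]$, supported in $\{|x'|<r\}$, equal to $1$ on $\{|x'|\leq r/2\}$ and such that $|\nabla\chi|\leq3/r$. The function
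\[
h=\ell+\chi\,(\sigma(0,\cdot)-\ell)
\]
is of class $C^1$ on $\R^{d-1}$, and $|\nabla h-\nabla\ell|=O(\rho+\delta)$. So Proposition~\ref{past} applies to $h$, provided $\rho$ and $\delta$ were chosen small enough.

After a translation in time, we obtain a Lipschitz datum whose solution at time $T$ agrees with $u_H(0)$ on $\{|x'|\leq r/2\}$. By the first part of Remark~\ref{global}, this solution has a Cantor part for every $t\in(T,T+t_0]$. The same remains true if the datum is cut off smoothly outside a large ball. The second part of the remark then gives a datum with a Cantor part for every $t>T$. This datum is still Lipschitz, since the copies are dilated by factors $\lambda^j\geq1$. A last rescaling of $(t,x)$ makes $T<1$.
\end{proof}

\begin{rem}
The four theorems apply in particular to the Burgers flux. Since $\kappa$ is arbitrarily small in Lemma~\ref{normal}, the solutions can be taken with values in any prescribed neighbourhood of $v_*$. By the last assertion of Proposition~\ref{cantor}, none of them belongs to $SBV_\loc((0,+\infty)\times\R^d)$.
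\end{rem}

\section{Smoother Level Sets and Open Problems}

The function $\phi$ which carries the Cantor part is of class $C^1$. With one more weak derivative, nondegeneracy does exclude the phenomenon, by an argument of Frobenius type.

\begin{prop}
Let $f$ be nondegenerate at almost every value. If $H\in W^{2,1}_\loc$ has zero drift in an open set, then $\partial_vH\neq0$ almost everywhere in that set.
\end{prop}

\begin{proof}
Let $A=\{\partial_vH=0\}$ and $N=(-\nabla_yH,1)$. The gradient of a Sobolev function vanishes almost everywhere on its zero set, so $\partial_vN=0$ almost everywhere on $A$. For the same reason, if $a^{(j)}(v)\cdot N=0$ almost everywhere on $A$, differentiation in $v$ gives $a^{(j+1)}(v)\cdot N=0$ almost everywhere on $A$. Starting from $R_H=0$, we find that the nonzero vector $N$ is orthogonal to $a,a',\dots,a^{(d)}$ almost everywhere on $A$. These vectors form a basis of $\R^{d+1}$ for almost every $v$, hence $A$ is negligible.
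\end{proof}

On the set where we found the Cantor part, the normal to the level set is $\nu(w)$, whose spatial part is orthogonal to $f''(w)$. So the examples say nothing against the weaker property that $\dive f'(u)$ has no Cantor part, which would be the analogue of the ``$SBV$--like'' regularity of~\cite{BY}.

The emission of a Cantor part uses a nonzero function, in the span of $1,v,f_1,\dots,f_d$, with a triple zero and a further zero nearby. No such function exists near a nondegenerate value when $d=2$. Moreover, our data contain corrugations at all scales. This leaves the following questions open.

\begin{prob}
Let $f$ be nondegenerate at every value. Is the solution of Problem~\eqref{law} of class $SBV_\loc$
\begin{enumerate}
\item when $d=2$ and $u_0$ is bounded and of class $SBV_\loc$?
\item when $2\leq d\leq4$ and $u_0$ is bounded and Lipschitz?
\item when $d$ is arbitrary and $u_0\in C_c^\infty(\R^d)$?
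\end{enumerate}
\end{prob}

\end{document}
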